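\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[mathscr]{euscript}
\usepackage{dsfont}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{recollection}[thm]{Recollection}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\einf}{\mathbb{E}_\infty}
\newcommand{\unit}{\mathds{1}}
\newcommand{\m}[1]{\mathscr{#1}}
\newcommand{\SH}{\mathrm{SH}}
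\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Prop}{\mathrm{Prop}}
\newcommand{\SmProj}{\mathrm{SmProj}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\PrSt}{\mathrm{Pr^{St}}}
\newcommand{\rmM}{\mathrm{M}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}

\title[A cut-and-paste Pontryagin-Thom construction]{A cut-and-paste Pontryagin-Thom construction\\ and a presentation of motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
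Classically, the Pontryagin-Thom construction requires tubular neighborhoods, and its algebraic counterpart requires $\bbA^1$-invariance and Nisnevich descent. We show that it is already forced by cut and paste: a 6-functor formalism on schemes which satisfies excision, and in which the compactly supported cohomology $\bbL$ of the affine line is invertible, is automatically $\bbA^1$-invariant and satisfies Poincar\'e duality. We deduce that, over any Noetherian base $S$ of finite dimension, the $\infty$-category of motivic spectra is freely generated by the proper $S$-schemes, subject only to the blow-up relation and the invertibility of $\bbL$. In other words, it has the same presentation as the localized Grothendieck ring of varieties. In characteristic zero, smooth projective varieties suffice. We also obtain a universal property for modules over motivic Thom spectra in which descent, homotopy invariance, and transfers are conclusions rather than axioms.
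\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The collapse map of Pontryagin and Thom \cite{Thom} turns a submanifold into a map to a Thom space. From it come Gysin maps, Atiyah duality, and the description of cobordism by Thom spectra. Quillen \cite{Quillen} read this description as a universal property, and Blakey and Keenan \cite{BK} recently lifted that universal property to $\infty$-categories. They show that, for a stable tangential structure $\varphi$, modules over the $\einf$-ring $\rmM\varphi$ are the same as presheaves on smooth manifolds which (a) satisfy descent, (b) are homotopy invariant, and (c) carry coherent $\varphi$-structured transfers. Their transfers come from the six operations in topology \cite{Volpe}, where the collapse map is supplied by tubular neighborhoods.

Algebraic varieties have no tubular neighborhoods, and the usual substitutes take these three properties as axioms. Morel and Voevodsky \cite{MV} impose (a) and (b) on smooth schemes, and only then obtain a collapse map; inverting $\bbP^1$ yields the $\infty$-category $\SH(S)$ of motivic spectra. Adding (c) presents modules over algebraic cobordism \cite{EHKSY}. Drew and Gallauer \cite{DG} characterize $\SH$ as the initial 6-functor formalism, but smooth base change and $\bbA^1$-invariance are part of their definition of such a formalism.

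There is a far more elementary way to organize invariants of varieties, namely by cut and paste. The Grothendieck ring $K_0(\mathrm{Var}_S)$ is generated by proper $S$-schemes, subject to the relation $[Y]-[C]=[Y']-[E]$ for each abstract blow-up, and for most purposes one inverts the Lefschetz class $[\bbP^1]-[\infty]$. Over a field of characteristic zero, Bittner \cite{Bittner} showed that smooth projective varieties and their smooth blow-ups suffice. None of (a), (b), or (c) appears in this presentation. In the present article we read the presentation in stable $\infty$-categories instead of rings, and we prove that what it presents is exactly $\SH(S)$.

\subsection{Main results}
Let $S$ be a Noetherian scheme of finite dimension and $\Prop_S$ the category of proper $S$-schemes. An \emph{abstract blow-up square} is a Cartesian square
\begin{equation}\label{eq:square}
\begin{tikzcd}
E\arrow[r]\arrow[d] & Y'\arrow[d]\\
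C\arrow[r] & Y
\end{tikzcd}
\end{equation}
in which $C\to Y$ is a closed immersion and $Y'\to Y$ is proper and an isomorphism over $Y\smallsetminus C$. A \emph{cut-and-paste theory} over $S$, with values in a stably symmetric monoidal $\infty$-category $\m{C}$, is a symmetric monoidal functor $h:\Prop_S^{\op}\to\m{C}$ such that:
\begin{enumerate}
\item $h(\varnothing)\simeq0$, and $h$ sends abstract blow-up squares to pullback squares;
\item the object $\bbL\equiv\fib\big(h(\bbP^1_S)\to h(\infty)\big)$ is invertible.
\end{enumerate}
The assignment $(f:Y\to S)\mapsto f_*\unit$ is such a theory with values in $\SH(S)$. Our main result is that it is the universal one.

\begin{thm}\label{thm:main}
For every presentably symmetric monoidal stable $\infty$-category $\m{C}$, composition with $(f:Y\to S)\mapsto f_*\unit$ is an equivalence from the space of symmetric monoidal left adjoints $\SH(S)\to\m{C}$ to the space of cut-and-paste theories over $S$ with values in $\m{C}$.
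\end{thm}

The theorem holds integrally and in every characteristic, and its proof does not use resolution of singularities. It says that the motivic stable homotopy groups of spheres are determined by proper schemes and their blow-up squares. It also says that a realization functor on $\SH(S)$ can be constructed without defining anything on an open variety.

The geometric input is a construction of the collapse map from cut and paste alone. By a \emph{scissors formalism} we mean a 6-functor formalism on the schemes of finite type over a base which satisfies excision and in which $\bbL$ is invertible; see Definition~\ref{def:scissors}. Nothing is assumed about smooth or \'etale morphisms.

\begin{thm}\label{thm:duality}
Let $D$ be a scissors formalism.
\begin{enumerate}
\item For every smooth morphism $f$, the functor $f^*$ has a left adjoint $f_\sharp$. It satisfies base change and the projection formula, and it commutes with morphisms of scissors formalisms.
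\item For the projection $p:\bbA^1_X\to X$, the functor $p^*$ is fully faithful.
\item For the zero section $s$ of $p$, we have $p_\sharp s_*\simeq\bbL^{-1}\otimes(-)$.
\end{enumerate}
Moreover, $\SH$ is the initial scissors formalism.
\end{thm}

Properties (1)--(3) are Voevodsky's remaining axioms. By the work of Ayoub and Cisinski--D\'eglise \cite{Ayoub,CD}, every scissors formalism therefore has Nisnevich descent, purity, Poincar\'e duality, and Gysin maps.

Next, we have a categorical form of Bittner's theorem. Let $\SmProj_k$ be the category of smooth projective $k$-schemes. Let $\Exc(\SmProj_k)$ be the $\infty$-category of presheaves of spectra on it which vanish on $\varnothing$ and send blow-ups along smooth closed subschemes to pullback squares. Define $\Exc(\Prop_S)$ in the same way, using abstract blow-up squares.

\begin{thm}\label{thm:bittner}
Let $k$ be a field of characteristic zero. Theorem~\ref{thm:main} remains true for $S=\operatorname{Spec}k$ when $\Prop_k$ is replaced by $\SmProj_k$ and abstract blow-ups by blow-ups along smooth centers. Furthermore, $Y\mapsto\Sigma^\infty_+Y$ induces a symmetric monoidal equivalence
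\begin{equation}
\Exc(\SmProj_k)\big[(\bbP^1,\infty)^{-1}\big]\xrightarrow{\sim}\SH(k).
\end{equation}
\end{thm}

Over a general base, the following extension principle survives.

\begin{cor}\label{cor:extension}
The underlying presheaf of any object of $\Exc(\Prop_S)[(\bbP^1,\infty)^{-1}]$ extends to an $\bbA^1$-invariant cdh sheaf on all $S$-schemes of finite type.
\end{cor}

Finally, we return to cobordism. Let $\varphi:\mathfrak{B}\to\mathrm{K}$ be a map of presheaves of grouplike $\einf$-monoids on smooth schemes, landing in the rank zero part of algebraic K-theory, and let $\rmM\varphi$ be its motivic Thom spectrum \cite[Section 16]{BH}. By Theorem~\ref{thm:duality}, every scissors formalism $D$ has a J-homomorphism $\mathrm{K}\to\Pic(D)$, obtained from that of $\SH$. A \emph{$\varphi$-orientation} of $D$ is an $\einf$-null-homotopy of its restriction to $\mathfrak{B}$, i.e., a coherent system of Thom isomorphisms. The following is the algebraic counterpart of the main results of \cite{BK}.

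\begin{cor}\label{cor:thom}
The initial $\varphi$-oriented scissors formalism is $X\mapsto\Mod_{\rmM\varphi}(\SH(X))$. In particular, the endomorphism $\einf$-ring of its unit over $X$ is the $\rmM\varphi$-cohomology spectrum of $X$.
\end{cor}

\subsection{Other flavors of cut and paste}
The invertibility of $\bbL$ cannot be weakened to dualizability. Over a finite field, $X\mapsto\Fun(X(\mathbb{F}_q),\Sp)$ satisfies all our other axioms and has $\bbL\simeq\unit^{\oplus q}$, but it is not $\bbA^1$-invariant.

The construction of the collapse map also applies to the real line; see Remark~\ref{rem:topology}. We do not treat stacks, and hence we say nothing about the orbifold questions raised in \cite{BK}. We also do not know how to prove Theorem~\ref{thm:bittner} without resolution of singularities.

\subsection{Relationship to other work}
From \cite{BK} we take the question, and the strategy of deducing a comparison of $\einf$-rings from a universal property of $\infty$-categories. Our proofs do not use its results.

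The closest earlier results are the following. Drew and Gallauer \cite{DG} prove that $\SH$ is initial once (1)--(3) of Theorem~\ref{thm:duality} are assumed, and we use their theorem. Zavyalov \cite{Zavyalov} deduces Poincar\'e duality in an abstract 6-functor formalism from excision and a theory of first Chern classes, in a setting where \'etale morphisms are assumed to behave as expected. We need no orientation and no hypothesis on \'etale morphisms. The duality criterion in Lemma~\ref{lem:criterion} is the one in \cite[Lecture V]{Scholze} and \cite{Zavyalov}.

The idea that blow-up excision and the invertibility of $\bbP^1$ create homotopies is due to Annala, Hoyois, and Iwasa \cite{AHI}. Using a Gysin map of Tang, they also prove Atiyah duality without $\bbA^1$-invariance, and they extend suitable cohomology theories from smooth projective to smooth varieties \cite{AHI2}. They work with sheaves on all smooth schemes, and the resulting $\infty$-category is larger than $\SH$. The use of elementary matrices in Lemma~\ref{lem:elementary} follows an argument of Morel \cite{Morel} in $\bbA^1$-homotopy theory.

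The extension of functors from smooth projective to singular varieties, and to compactly supported theories, goes back to Gillet--Soul\'e and Guill\'en--Navarro Aznar \cite{GS,GN}; see also \cite{Voevodsky,Kuijper}. Lemma~\ref{lem:open} and Appendix~\ref{app} are versions of their arguments.

\subsection{Outline}
In Section~\ref{sec:scissors} we define scissors formalisms and recall a criterion for Poincar\'e duality. In Section~\ref{sec:collapse} we construct the Pontryagin-Thom class of the origin in $\bbA^1$ and prove parts (1)--(3) of Theorem~\ref{thm:duality}. In Section~\ref{sec:universal} we show that the universal cut-and-paste theories over varying bases form a scissors formalism. In Section~\ref{sec:identify} we identify this formalism with $\SH$ and deduce the remaining results.

\subsection{Notation and terminology}
We use the language of \cite{HA}, together with the following conventions.
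\begin{itemize}
\item $B$ is a Noetherian scheme of finite dimension, and $\Sch$ is the category of $B$-schemes of finite type. All schemes and fiber products are classical.
\item $\PrSt$ is the symmetric monoidal $\infty$-category of presentable stable $\infty$-categories and left adjoints.
\item $\m{C}[T^{-1}]$ is the formal inversion of an object $T$ \cite[Section 2.1]{Robalo}, and $\m{C}^\omega\subset\m{C}$ is the subcategory of compact objects.
\item A functor \emph{commutes} with an adjoint if the exchange transformation is invertible.
\item Symmetric monoidal functors $\Prop_X^{\op}\to\m{C}$ are identified with functors $\Prop_X^{\op}\to\CAlg(\m{C})$ which preserve finite coproducts.
\end{itemize}

\section{Scissors formalisms}\label{sec:scissors}

\subsection{Excision and the six operations}

\begin{defin}\label{def:scissors}
A \emph{scissors formalism} is a functor $D:\Sch^{\op}\to\CAlg(\PrSt)$, with transition functors $f^*$, satisfying the following conditions.
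\begin{itemize}
\item[(P)] For every proper morphism $f$, the right adjoint $f_*$ preserves colimits, commutes with base change, and satisfies the projection formula.
\item[(E)] $D(\varnothing)\simeq0$. For every closed immersion $i$ with open complement $j$, the functor $j^*$ has a fully faithful left adjoint $j_!$, and $j_!j^*\to\id\to i_*i^*$ is a cofiber sequence.
\item[(L)] For $\pi:\bbP^1_B\to B$, the fiber $\bbL\in D(B)$ of the restriction $\pi_*\unit\to\unit$ to $\infty$ is invertible.
\end{itemize}
A \emph{morphism} of scissors formalisms is a natural transformation which commutes with $f_*$ for all proper $f$.
\end{defin}

\begin{example}
$\SH$ is a scissors formalism, with $\bbL\simeq\unit(-1)[-2]$. This follows from the localization theorem of \cite{MV} and from \cite[Theorem 2.4.50]{CD}.
\end{example}

\begin{lem}\label{lem:six}
Let $D$ be a scissors formalism. For an open immersion $j$, the functor $j_!$ satisfies base change and the projection formula, and it commutes with morphisms of scissors formalisms. Moreover, $D$ extends, naturally in $D$, to a 6-functor formalism in which $f_!$ is defined for all separated $f$ and $f_!\simeq f_*$ for proper $f$.
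\end{lem}

\begin{proof}
Let $I\equiv\fib(\unit\to i_*\unit)$, where $i$ is a closed complement of $j$. By (P) and (E), we have $j_!j^*\simeq I\otimes(-)$. The object $I$ is preserved by pullbacks and by morphisms of scissors formalisms. Since $j^*$ is essentially surjective, the first claim follows.

If $f$ is proper, and $f'$ and $j'$ are the base changes of $f$ and $j$ along one another, then
\[
j_!f'_*j'^*M\simeq I\otimes f_*M\simeq f_*(f^*I\otimes M)\simeq f_*j'_!j'^*M.
\]
Hence $j_!f'_*\simeq f_*j'_!$. By Nagata's theorem, every separated morphism is an open immersion followed by a proper morphism. These are the hypotheses of the extension theorem \cite[Proposition 3.3.3]{HM}, which is natural in $D$ by \cite{CLL}.
\end{proof}

\begin{notation}
For a separated morphism $f:X\to Y$, we write $\Gamma_c(X)\equiv f_!\unit\in D(Y)$. This construction commutes with base change and sends fiber products over $Y$ to tensor products. A closed subscheme $Z\subset X$ with complement $U$ gives a cofiber sequence
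\begin{equation}\label{eq:excision}
\Gamma_c(U)\to\Gamma_c(X)\to\Gamma_c(Z)\xrightarrow{\partial}\Gamma_c(U)[1].
\end{equation}
In particular, $\bbL\simeq\Gamma_c(\bbA^1)$. We use the same symbol for an object and its pullbacks.
\end{notation}

\begin{rem}\label{rem:theory}
For each $X\in\Sch$, the assignment $(f:Y\to X)\mapsto f_*\unit$ is a cut-and-paste theory with values in $D(X)$. Indeed, it is symmetric monoidal by (P). On a square \eqref{eq:square}, the two horizontal fibers are both identified with $\Gamma_c(Y\smallsetminus C)$ by \eqref{eq:excision}.
\end{rem}

\subsection{Duality data}

\begin{defin}
A morphism in $\Sch$ is \emph{sharp} if each of its base changes $f$ has the following property. In every scissors formalism, $f^*$ has a left adjoint $f_\sharp$ which satisfies base change and the projection formula and which commutes with morphisms of scissors formalisms.
\end{defin}

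\begin{lem}\label{lem:local}
Open immersions are sharp, and sharp morphisms are closed under composition. If $f:X\to S$ is sharp on each member of an open cover of $X$, then $f$ is sharp.
\end{lem}

\begin{proof}
The first claim is Lemma~\ref{lem:six}, and the second is clear. For the third, choose a finite subcover $\{U_a\}$, with closed complements $i_a:Z_a\to X$. For a nonempty set $A$ of indices, let $j_A$ be the inclusion of $\bigcap_{a\in A}U_a$. The tensor product of the maps $j_{a!}\unit\to\unit$ is a cube with total cofiber $\bigotimes_ai_{a*}\unit$. This vanishes, because $\bigcap_aZ_a$ is empty. Thus every $M\in D(X)$ is a finite colimit of the objects $j_{A!}j_A^*M$.

On an object $j_{A!}N$, the left adjoint of $f^*$ exists and is given by $(fj_A)_\sharp N$. It therefore exists on every object. The three exchange transformations are invertible on the objects $j_{A!}N$, and hence on all objects.
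\end{proof}

\begin{defin}
Let $D$ be a scissors formalism and $f:X\to S$ a separated morphism. Write $\Delta$ for its diagonal and $p_1,p_2:X\times_SX\to X$ for the projections. A \emph{duality datum} for $f$ consists of an invertible object $\Lambda\in D(S)$ and maps
\[
\alpha:\Delta_!\unit\to\Lambda\ \text{ in }D(X\times_SX),\qquad\beta:f_!\Lambda\to\unit\ \text{ in }D(S),
\]
such that, for $r=1,2$, the following endomorphism of $\unit\in D(X)$ is invertible:
\begin{equation}\label{eq:triangle}
u_r:\unit\simeq p_{r!}\Delta_!\unit\xrightarrow{p_{r!}\alpha}p_{r!}\Lambda\simeq f^*f_!\Lambda\xrightarrow{f^*\beta}\unit.
\end{equation}
\end{defin}

\begin{lem}\label{lem:criterion}
Given a duality datum, $F\equiv f_!(\Lambda\otimes-)$ is left adjoint to $f^*$, with counit $\beta\otimes(-)$. If $f$ has a duality datum in every scissors formalism, then $f$ is sharp.
\end{lem}

\begin{proof}
By the projection formula, $\beta$ defines $\varepsilon:Ff^*\to\id$. By base change, $\alpha$ defines
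\[
\eta:N\simeq p_{1!}(\Delta_!\unit\otimes p_2^*N)\to p_{1!}(\Lambda\otimes p_2^*N)\simeq f^*FN.
\]
The composite $f^*\to f^*Ff^*\to f^*$ is the tensor product with $u_1$. Using $f_!p_{1!}\simeq f_!p_{2!}$, the composite $FN\to Ff^*FN\to FN$ is identified with $F(u_2\otimes N)$, up to the symmetry automorphism of $\Lambda\otimes\Lambda$. So both composites are invertible. It follows that the maps
\[
\Map(N,f^*M)\rightleftarrows\Map(FN,M)
\]
defined by $\varepsilon$ and $\eta$ have invertible composites in both orders. Hence $\varepsilon$ is the counit of an adjunction.

Base change and morphisms of scissors formalisms carry duality data to duality data. They commute with $F$ compatibly with $\varepsilon$, and so does the tensor product with an object of $D(S)$. By the triangle identities, an equivalence which is compatible with the counits agrees with the exchange transformation. This proves the second claim.
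\end{proof}

\section{The Pontryagin-Thom class}\label{sec:collapse}
Throughout this section we fix a scissors formalism $D$. Equalities of morphisms are understood in the homotopy category.

\subsection{Automorphisms of the line}
Let $Y\in\Sch$. The invertibility of $\bbL$ enters through the following observation. The automorphism group of an invertible object of $D(Y)$ is canonically isomorphic to $\Aut(\unit)$, and is therefore abelian.

\begin{lem}\label{lem:translation}
For every $b\in\mathcal{O}(Y)$, the translation $\tau_b:x\mapsto x+b$ of $\bbA^1_Y$ acts as the identity on $\bbL\in D(Y)$.
\end{lem}

\begin{proof}
The automorphism $\tau_b\times\id$ of $\bbA^2_Y$ is a commutator of the automorphisms $(x,y)\mapsto(x+by,y)$ and $(x,y)\mapsto(x,y+1)$. It therefore acts as the identity on the invertible object $\Gamma_c(\bbA^2_Y)\simeq\bbL\otimes\bbL$. On the other hand, it acts as $\tau_b\otimes\id$, and $(-)\otimes\bbL$ is an equivalence.
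\end{proof}

\begin{lem}\label{lem:elementary}
The following hold in $D(Y)$.
\begin{enumerate}
\item The restriction map $\bbL=\Gamma_c(\bbA^1)\to\Gamma_c(\{0\})=\unit$ is zero.
\item For every unit $t\in\mathcal{O}(Y)^\times$, the automorphism $x\mapsto t^2x$ acts as the identity on $\bbL$.
\end{enumerate}
\end{lem}

\begin{proof}
The inclusion of $\bbL$ and the unit map give a splitting $\Gamma_c(\bbP^1)\simeq\bbL\oplus\unit$. An automorphism of $\bbP^1_Y$ which fixes $\infty$ acts diagonally: on $\bbL$ through its restriction to $\bbA^1_Y$, and on $\unit$ as the identity. By Lemma~\ref{lem:translation}, the upper triangular elementary matrices thus act as the identity on $\Gamma_c(\bbP^1)$. So do the lower triangular ones, which are conjugate to them.

The subgroup of $\mathrm{GL}_2(\mathcal{O}(Y))$ generated by the elementary matrices contains
\[
w_t\equiv\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-t^{-1}&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}=\begin{pmatrix}0&t\\-t^{-1}&0\end{pmatrix}
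\]
for each unit $t$. Since $w_1$ exchanges $0$ and $\infty$, the restrictions $\Gamma_c(\bbP^1)\to\unit$ to these two points agree. The restriction to $\infty$ vanishes on $\bbL$, whence (1). The matrix $w_tw_1^{-1}=\operatorname{diag}(t,t^{-1})$ fixes $\infty$ and acts on $\bbA^1_Y$ by $x\mapsto t^2x$, whence (2).
\end{proof}

\subsection{The collapse map}
Let $p:\bbA^1_B\to B$ be the projection and $s$ the zero section. In topology, collapsing the line onto the Thom space of the origin induces a map $s_*\bbL\to\unit$. We now build such a map by specialization.

\begin{construction}\label{con:gamma}
Let $G\equiv\Gamma_c(\Gm)\in D(B)$, and let $\delta:\unit\to G[1]$ be the boundary map \eqref{eq:excision} for $\{0\}\subset\bbA^1$. By Lemma~\ref{lem:elementary}(1), $\delta$ has a retraction. Choose one, and call it $\rho:G[1]\to\unit$.

Regard $\bbA^2$ as a scheme over $\bbA^1$ by means of
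\begin{equation}
\bbA^2\to\bbA^1,\qquad(t,u)\mapsto x=t^2u.
\end{equation}
This is the deformation to the normal cone of the origin, pulled back along $t\mapsto t^2$. The closed subscheme $\{t=0\}$ is an affine line lying over the origin, so its $\Gamma_c$ in $D(\bbA^1)$ is $s_*\bbL$. The open complement is identified with $\Gm\times\bbA^1$ by the coordinates $(t,x)$, so its $\Gamma_c$ in $D(\bbA^1)$ is $p^*G$. The \emph{Pontryagin-Thom class} is the composite
\begin{equation}
\gamma:s_*\bbL\xrightarrow{\ \partial\ }p^*G[1]\xrightarrow{p^*\rho}\unit\qquad\text{in }D(\bbA^1).
\end{equation}
\end{construction}

\begin{prop}\label{prop:degree}
The map $p_!\gamma:\bbL\to\bbL$ is the identity.
\end{prop}

\begin{proof}
Let $O\equiv\{t\neq0\}\subset\bbA^2$. In $D(B)$, the map $p_!\gamma$ is the composite
\[
\bbL\xrightarrow{p_!\partial}\Gamma_c(O)[1]\xrightarrow{p_!p^*\rho}\bbL,
\]
and $p_!\partial$ is the boundary map for $\{t=0\}\subset\bbA^2$. There are two K\"unneth equivalences $\Gamma_c(O)\simeq G\otimes\bbL$, given by the coordinates $(t,u)$ and by the coordinates $(t,x)$. Under the first, $p_!\partial$ becomes $\delta\otimes\id$. Under the second, $p_!p^*\rho$ becomes $\rho\otimes\id$.

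The two equivalences differ by the action of the automorphism $(t,u)\mapsto(t,t^2u)$ of $\Gm\times\bbA^1$. This is an automorphism over $\Gm$. Its action on $G\otimes\bbL$ is therefore obtained by applying $(\Gm\to B)_!$ to its action on $\bbL\in D(\Gm)$. By Lemma~\ref{lem:elementary}(2) with $Y=\Gm$, the latter action is the identity. Hence $p_!\gamma=\rho\delta\otimes\id=\id$.
\end{proof}

\subsection{Smooth morphisms}

\begin{prop}\label{prop:line}
For every $X\in\Sch$, the projection $p:\bbA^1_X\to X$ is sharp, and $p_\sharp\simeq p_!(\bbL^{-1}\otimes-)$. The functor $p^*$ is fully faithful, and $p_\sharp s_*\simeq\bbL^{-1}\otimes(-)$.
\end{prop}

\begin{proof}
Let $\Lambda\equiv\bbL^{-1}$, and let $\beta:p_!\Lambda\simeq\bbL\otimes\bbL^{-1}\simeq\unit$ be the tautological equivalence. The diagonal is the preimage of the origin under $d(x_1,x_2)=x_2-x_1$. We may therefore set
\[
\alpha\equiv d^*\gamma\otimes\bbL^{-1}:\Delta_!\unit\to\Lambda.
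\]
For $r=1,2$, the map $(p_r,d)$ is an automorphism of $\bbA^2_X$. It identifies $p_{r!}d^*\gamma$ with a base change of $p_!\gamma$, which is invertible by Proposition~\ref{prop:degree}. Thus $(\Lambda,\alpha,\beta)$ is a duality datum, and Lemma~\ref{lem:criterion} applies.

The counit $\beta\otimes(-)$ is invertible, so $p^*$ is fully faithful. The last claim follows from $p_!s_*\simeq\id$.
\end{proof}

To treat \'etale morphisms, we use $\gamma$ to define a trace.

\begin{construction}\label{con:trace}
Let $V\subset\bbA^1_Y$ be open and $g\in\mathcal{O}(V)$, with zero scheme $i:Z\to V$. Pulling back $\gamma$ along $g:V\to\bbA^1$ gives a map $i_*\bbL\to\unit$ in $D(V)$. Pushing forward to $Y$ and extending by zero, we obtain
\begin{equation}
\tr_g:\Gamma_c(Z)\otimes\bbL\to\Gamma_c(V)\to\Gamma_c(\bbA^1)=\bbL\qquad\text{in }D(Y).
\end{equation}
The map $\tr_g$ commutes with base change in $Y$. If $V'\subset V$ is open, then $\tr_{g|V'}$ is the composite of $\tr_g$ with extension by zero along $Z\cap V'\subset Z$.
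\end{construction}

\begin{lem}\label{lem:root}
Let $a\in\mathcal{O}(Y)$, and let $q\in\mathcal{O}(Y)[x]$ be such that $q(a)$ is a unit. Let $g=(x-a)q$ on $V=\{q\neq0\}$, so that $Z$ is the section $x=a$. Then $\tr_g:\bbL\to\bbL$ is invertible.
\end{lem}

\begin{proof}
Over $Y\times\bbA^1$, with second coordinate $\lambda$, consider
\[
q_\lambda\equiv q(a)+\lambda\big(q-q(a)\big),\qquad V_\lambda\equiv\{q_\lambda\neq0\},\qquad g_\lambda\equiv(x-a)q_\lambda.
\]
Since $q_\lambda(a)=q(a)$ is a unit, the zero scheme of $g_\lambda$ on $V_\lambda$ is again the section $x=a$. So $\tr_{g_\lambda}$ is an endomorphism of $\bbL\in D(Y\times\bbA^1)$. By Proposition~\ref{prop:line} it is pulled back from $Y$, and so its restrictions to $\lambda=0$ and $\lambda=1$ agree.

At $\lambda=1$ we obtain $\tr_g$. At $\lambda=0$, the function $g_0=q(a)(x-a)$ is an automorphism of $\bbA^1_Y$. It identifies $\tr_{g_0}$ with a base change of $p_!\gamma$, which is invertible.
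\end{proof}

\begin{prop}\label{prop:etale}
\'Etale morphisms are sharp.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:local} and the local structure of \'etale morphisms, it suffices to treat $f:X\to S$, where $S$ is affine and $X$ is the zero scheme of a polynomial $g\in\mathcal{O}(S)[x]$ in the open set $\{g'\neq0\}\subset\bbA^1_S$.

The diagonal of $f$ is an open immersion. Take $\Lambda\equiv\unit$, let $\alpha:\Delta_!\unit\to\unit$ be the counit, and let $\beta\equiv\tr_g\otimes\bbL^{-1}:f_!\unit\to\unit$. By symmetry $u_1=u_2$, so it remains to show that $u_1$ is invertible.

Let $a\in\mathcal{O}(X)$ be the tautological root of $g$. In $\mathcal{O}(X)[x]$ we have $g=(x-a)q$, where $q(a)=g'(a)$ is a unit. The diagonal is the intersection of $X\times_SX\subset\bbA^1_X$ with $\{q\neq0\}$. By the two compatibilities in Construction~\ref{con:trace}, the map $u_1\otimes\bbL$ is the trace of $g$ on $\{g'\neq0,\ q\neq0\}\subset\bbA^1_X$. This open set and $\{q\neq0\}$ contain the same zeros of $g$, so they give the same trace. We conclude by Lemma~\ref{lem:root}.
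\end{proof}

\begin{proof}[Proof of parts \textup{(1)--(3)} of Theorem~\ref{thm:duality}]
Locally on its source, a smooth morphism is a composite of an \'etale morphism, projections from affine lines, and an open immersion. It is therefore sharp by Lemma~\ref{lem:local} and Propositions~\ref{prop:line} and \ref{prop:etale}. This is (1), and (2) and (3) are contained in Proposition~\ref{prop:line}.
\end{proof}

\begin{rem}\label{rem:topology}
Up to and including Proposition~\ref{prop:line}, this section uses only the ring structure of the line and the action of $\mathrm{GL}_2$ on the projective line. The same proofs therefore apply to a formalism on locally compact Hausdorff spaces satisfying (P), (E), and (L), with $\bbR$ in place of $\bbA^1$. So in the topological setting of \cite{BK,Volpe} as well, homotopy invariance and Poincar\'e duality for $\bbR$ follow formally from the invertibility of $\Gamma_c(\bbR)$.
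\end{rem}

\section{The universal cut-and-paste theory}\label{sec:universal}

\begin{construction}
For $X\in\Sch$, equip $\Fun(\Prop_X,\Sp)$ with the Day convolution product, and write $h(Y)\equiv\Sigma^\infty_+\operatorname{Hom}_X(Y,-)$. This is the free object of $\CAlg(\PrSt)$ on $\Prop_X^{\op}$. Let $\m{U}^{\eff}(X)$ be its quotient by the localizing subcategory generated by $h(\varnothing)$ and the total fibers of $h$ on abstract blow-up squares. Such squares are stable under base change, so this subcategory is a tensor ideal. Define
\begin{equation}
\m{U}(X)\equiv\m{U}^{\eff}(X)[\bbL^{-1}].
\end{equation}
By construction, $h:\Prop_X^{\op}\to\m{U}(X)$ is the universal cut-and-paste theory with values in $\CAlg(\PrSt)$. The objects $h(Y)\otimes\bbL^{\otimes n}$ generate $\m{U}(X)$ as a localizing subcategory. Base change of schemes makes $\m{U}$ a functor $\Sch^{\op}\to\CAlg(\PrSt)$.
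\end{construction}

\begin{lem}\label{lem:proper}
$\m{U}$ satisfies \textup{(P)} and \textup{(L)}. For a proper morphism $f:X'\to X$ and $Y\in\Prop_{X'}$, we have $f_*h(Y)\simeq h(Y)$, where on the right $Y$ is regarded as an $X$-scheme.
\end{lem}

\begin{proof}
Composition with $f$ is left adjoint to base change $\Prop_X\to\Prop_{X'}$, and so it is right adjoint on the opposite categories. Passing to free presentable stable $\infty$-categories gives an adjunction $f^*\dashv f_*$ in which both functors preserve colimits. The base change and projection formulas hold on the generators $h(Y)$, where they express the transitivity of fiber products. Both functors preserve $\varnothing$ and abstract blow-up squares, so all of this descends to $\m{U}^{\eff}$.

By the projection formula, the adjunction is $\m{U}^{\eff}(B)$-linear. Since
\[
\m{U}(X)\simeq\m{U}^{\eff}(X)\otimes_{\m{U}^{\eff}(B)}\m{U}(B),
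\]
the adjunction and both formulas pass to $\m{U}$. This proves (P) and the formula for $f_*h(Y)$. Condition (L) now holds by construction.
\end{proof}

\begin{lem}\label{lem:open}
Let $Z\subset X$ be a closed subscheme with open complement $U$. Composition with $\Prop_X\to\Prop_U$ identifies cut-and-paste theories over $U$ with those cut-and-paste theories $h$ over $X$ for which $h(Z)\simeq0$.
\end{lem}

\begin{proof}
Let $W$ be the class of morphisms in $\Prop_X$ which become isomorphisms over $U$. It is stable under composition and base change. If two morphisms $Y\rightrightarrows Y'$ agree over $U$, then their equalizer is a closed subscheme of $Y$ whose inclusion lies in $W$. So $W$ admits a calculus of fractions, and the $\infty$-categorical localization $\Prop_X[W^{-1}]$ is the ordinary one \cite{DK}.

The functor $\Prop_X[W^{-1}]\to\Prop_U$ is faithful by the remark on equalizers. It is full, since the scheme-theoretic closure in $Y\times_XY'$ of the graph of a morphism $Y_U\to Y'_U$ maps to $Y$ by a morphism in $W$. It is essentially surjective by Nagata's theorem, since a proper $U$-scheme $Y$ is the restriction to $U$ of any compactification over $X$ in which $Y$ is schematically dense. Thus $\Prop_U\simeq\Prop_X[W^{-1}]$.

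A theory over $U$ clearly gives a theory over $X$ with $h(Z)\simeq0$. Conversely, suppose that $h(Z)\simeq0$. Then $h$ vanishes on all proper $Z$-schemes, since their values are $h(Z)$-algebras. A morphism $Y'\to Y$ in $W$ forms an abstract blow-up square with $C=Y\times_XZ$, and so $h$ inverts it. Hence $h$ factors uniquely through a functor $\Prop_U^{\op}\to\CAlg(\m{C})$. This functor preserves finite coproducts, because $\Prop_X\to\Prop_U$ is essentially surjective and preserves finite products. It has the same $\bbL$ as $h$.

It remains to see that every abstract blow-up square \eqref{eq:square} over $U$ extends to one over $X$. By the above, $Y'\to Y$ extends to a morphism $\overline{Y}'\to\overline{Y}$ in $\Prop_X$. Let $\overline{C}\subset\overline{Y}$ be the scheme-theoretic union of $\overline{Y}\times_XZ$ and the closure of $C$. Then $\overline{C}$ restricts to $C$ over $U$, and $\overline{Y}'\to\overline{Y}$ is an isomorphism over $\overline{Y}\smallsetminus\overline{C}=Y\smallsetminus C$.
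\end{proof}

\begin{prop}\label{prop:Uscissors}
$\m{U}$ is a scissors formalism.
\end{prop}

\begin{proof}
We must verify (E). Over the empty scheme we have $\unit=h(\varnothing)\simeq0$. Let $i:Z\to X$ be a closed immersion with open complement $j:U\to X$. Since $Z\times_XZ=Z$, the algebra $h(Z)\in\m{U}(X)$ is idempotent. By Lemma~\ref{lem:proper}, we have $i_*i^*\simeq h(Z)\otimes(-)$.

Let $I\equiv\fib(\unit\to h(Z))$. As for any idempotent algebra, the functor
\[
I\otimes(-):\m{U}(X)\to I\otimes\m{U}(X)
\]
is the quotient by the localizing ideal generated by $h(Z)$, and the inclusion of $I\otimes\m{U}(X)$ is its left adjoint. In particular, it is the initial morphism in $\CAlg(\PrSt)$ out of $\m{U}(X)$ which annihilates $h(Z)$. By Lemma~\ref{lem:open}, $j^*$ has the same universal property. So $j^*$ has a fully faithful left adjoint $j_!$ with $j_!j^*\simeq I\otimes(-)$, which proves (E).
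\end{proof}

\begin{lem}\label{lem:realization}
For every scissors formalism $D$, there is a morphism $\Phi_D:\m{U}\to D$ which classifies, over each $X$, the theory $(f:Y\to X)\mapsto f_*\unit$. Moreover, every endomorphism of the scissors formalism $\m{U}$ is equivalent to the identity on each $\m{U}(X)$.
\end{lem}

\begin{proof}
Let $\m{E}\to\Sch^{\op}$ be the coCartesian fibration classified by $X\mapsto\CAlg(D(X))$. It is also a Cartesian fibration, because the functors $f^*$ have right adjoints. Let $\Prop\to\Sch$ be the fibration whose objects are the proper morphisms $f:Y\to X$, projected to $X$. Taking the source of the Cartesian edge $f_*\unit_Y\to\unit_Y$ defines a functor $\Prop^{\op}\to\m{E}$ over $\Sch^{\op}$. By proper base change, this functor preserves coCartesian edges. It therefore straightens to functors
\[
h_D:\Prop_X^{\op}\to\CAlg(D(X))
\]
which are natural in $X$. They are cut-and-paste theories by Remark~\ref{rem:theory}, so they induce a natural transformation $\Phi_D:\m{U}\to D$. By Lemma~\ref{lem:proper} and the projection formula, $\Phi_D$ commutes with proper pushforward on the generators $h(Y)\otimes\bbL^{\otimes n}$. Hence it is a morphism of scissors formalisms.

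For a morphism $\Theta:D\to D'$, the exchange transformations give a natural equivalence $\Theta h_D\simeq h_{D'}$. For $D=\m{U}$, we have $h_{\m{U}}\simeq h$ by the construction of $f_*$ in Lemma~\ref{lem:proper}. So an endomorphism $\Theta$ of $\m{U}$ satisfies $\Theta h\simeq h$, and the last claim follows from the universal property of $\m{U}(X)$.
\end{proof}

\section{Identifying motivic spectra}\label{sec:identify}

\subsection{The comparison}
We use two results from the literature.

\begin{recollection}\label{rec:DG}
Call a functor $D:\Sch^{\op}\to\CAlg(\PrSt)$ a \emph{coefficient system} if it has the following properties.
\begin{itemize}
\item For smooth $f$, the functor $f^*$ has a left adjoint $f_\sharp$ satisfying base change and the projection formula.
\item $D(\varnothing)\simeq0$, and for a closed immersion $i$ with open complement $j$, the functor $i_*$ is fully faithful with essential image the kernel of $j^*$.
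\item For $p:\bbA^1_X\to X$, the functor $p^*$ is fully faithful and $p_\sharp s_*$ is an equivalence.
\end{itemize}
Morphisms are natural transformations which commute with $f_\sharp$ for smooth $f$. Then:
\begin{enumerate}
\item $\SH$ is the initial coefficient system \cite[Theorem 7.14]{DG};
\item a morphism between coefficient systems satisfying (P) commutes with $f_*$ for all proper $f$ \cite[Proposition 2.4.53]{CD}.
\end{enumerate}
\end{recollection}

\begin{proof}[End of the proof of Theorem~\ref{thm:duality}]
In a scissors formalism, base change gives $i^*i_*\simeq\id$ and $j^*i_*\simeq0$. Together with (E), this is the second property in Recollection~\ref{rec:DG}. By parts (1)--(3) of the theorem, every scissors formalism is thus a coefficient system, and every morphism of scissors formalisms is a morphism of coefficient systems. By Recollection~\ref{rec:DG}(2), the converse statement about morphisms also holds. So the scissors formalisms form a full subcategory of the coefficient systems. This subcategory contains the initial object $\SH$.
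\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $B=S$. By Proposition~\ref{prop:Uscissors} and Theorem~\ref{thm:duality}, there is a morphism of scissors formalisms $\Psi:\SH\to\m{U}$. Lemma~\ref{lem:realization} provides a morphism $\Phi\equiv\Phi_{\SH}:\m{U}\to\SH$. We have $\Phi\Psi\simeq\id$ because $\SH$ is initial, and $\Psi\Phi\simeq\id$ on $\m{U}(S)$ by Lemma~\ref{lem:realization}. Hence $\Phi:\m{U}(S)\to\SH(S)$ is an equivalence. It carries the universal theory $h$ to $(f:Y\to S)\mapsto f_*\unit$.
\end{proof}

\subsection{Presheaves on proper schemes}
Let $\m{K}(S)$ be the initial small, idempotent complete, stably symmetric monoidal $\infty$-category equipped with a cut-and-paste theory. It is obtained by inverting $\bbL$ in $\m{U}^{\eff}(S)^\omega$, among such $\infty$-categories. Its Ind-completion has the universal property of $\m{U}(S)$. By Theorem~\ref{thm:main},
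\begin{equation}\label{eq:compact}
\m{K}(S)\simeq\SH(S)^\omega.
\end{equation}
Passing to opposite $\infty$-categories exchanges pullbacks with pushouts and preserves invertible objects. So $\m{K}(S)^{\op}$ is the initial such $\infty$-category receiving a \emph{covariant} symmetric monoidal functor from $\Prop_S$ which kills $\varnothing$, sends abstract blow-up squares to pushouts, and makes $(\bbP^1,\infty)$ invertible. Taking Ind-completions and comparing universal properties, we find
\begin{equation}\label{eq:dual}
\Exc(\Prop_S)\big[(\bbP^1,\infty)^{-1}\big]\simeq\Ind\big(\m{K}(S)^{\op}\big)\simeq\Fun^{\mathrm{L}}(\SH(S),\Sp).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:extension}]
Under \eqref{eq:dual}, an object $E$ corresponds to a colimit-preserving functor $\widehat{E}:\SH(S)\to\Sp$, and the underlying presheaf of $E$ sends a proper morphism $f:Y\to S$ to $\widehat{E}(f_*\unit)$. Use the same formula for all $f$ of finite type. The functor $(f:Y\to S)\mapsto f_*\unit\in\SH(S)$ is $\bbA^1$-invariant, and it sends Nisnevich squares and abstract blow-up squares to pullbacks \cite[Section 3.3]{CD}. The exact functor $\widehat{E}$ preserves these properties.
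\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bittner}]
By Proposition~\ref{prop:appendix}, there is a symmetric monoidal equivalence $\Exc(\SmProj_k)\simeq\Exc(\Prop_k)$ compatible with representable objects. Pass to compact objects, invert $(\bbP^1,\infty)$, and take opposite $\infty$-categories. It follows that $\m{K}(k)$ is also the initial target of a theory defined only on $\SmProj_k$. The first claim now follows from \eqref{eq:compact}.

In particular, $\SH(k)^\omega$ is generated as a thick subcategory by the objects $f_*\unit\otimes\bbL^{\otimes n}$, where $f:Y\to\operatorname{Spec}k$ is smooth and projective. By Atiyah duality \cite[Section 2.4]{CD}, the object $\Sigma^\infty_+Y=f_\sharp\unit$ is dualizable with dual $f_*\unit$. So every object of $\SH(k)^\omega$ is dualizable, and duality is a symmetric monoidal equivalence $(\SH(k)^\omega)^{\op}\simeq\SH(k)^\omega$. The composite
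\[
\SmProj_k\to\m{K}(k)^{\op}\simeq(\SH(k)^\omega)^{\op}\simeq\SH(k)^\omega
\]
is $Y\mapsto\Sigma^\infty_+Y$. Taking Ind-completions and using \eqref{eq:dual} gives the second claim.
\end{proof}

\subsection{Thom spectra}

\begin{proof}[Proof of Corollary~\ref{cor:thom}]
We have
\[
\Mod_{\rmM\varphi}(\SH(X))\simeq\SH(X)\otimes_{\SH(B)}\Mod_{\rmM\varphi}(\SH(B)).
\]
Conditions (P), (E), and (L) are preserved by this extension of scalars, so the left side is a scissors formalism.

Let $D$ be a scissors formalism. Let $\Psi:\SH\to D$ be the essentially unique morphism, let $\Psi_*$ be its right adjoint, and put $A\equiv\Psi_*\unit\in\CAlg(\SH(B))$. Any natural extension of $\Psi$ to $\rmM\varphi$-modules commutes with proper pushforward, since it does so on free modules. By the displayed formula, morphisms $\Mod_{\rmM\varphi}(\SH(-))\to D$ are therefore the same as $\einf$-maps $\Psi(\rmM\varphi)\to\unit$ in $D(B)$. These are in turn the same as $\einf$-maps $\rmM\varphi\to A$.

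By the universal property of Thom spectra (\cite[Section 16]{BH}, \cite[Proposition 2.2]{Kaminski}), the space of $\einf$-maps $\rmM\varphi\to A$ is the space of $\einf$-null-homotopies of the map of presheaves
\[
\mathfrak{B}\to\Pic(\SH(-))\to\Pic\big(\Mod_A(\SH(-))\big)
\]
on smooth $B$-schemes. Since $\Psi$ commutes with $f_\sharp$ for smooth $f$, its right adjoint commutes with smooth pullback. Hence, for $X$ smooth over $B$ and invertible objects $M,N\in\SH(X)$, we have
\[
\Map_A(A\otimes M,A\otimes N)\simeq\Map(M\otimes N^{-1},\Psi_*\unit)\simeq\Map(\Psi M,\Psi N).
\]
So $\Mod_A(\SH(X))\to D(X)$ is fully faithful on the modules induced from invertible objects. It therefore identifies the null-homotopies above with the $\varphi$-orientations of $D$.

We have shown that $\Mod_{\rmM\varphi}(\SH(-))$ corepresents $\varphi$-orientations, which is the first claim. The second follows, since its unit over $X$ is the pullback of $\rmM\varphi$.
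\end{proof}

\appendix
\section{From proper to smooth projective varieties}\label{app}
The following statement is known in closely related forms \cite{GN,Voevodsky,Kuijper}; we include a proof of the form we use. The center of a smooth blow-up is allowed to contain connected components, so presheaves in $\Exc(\SmProj_k)$ send disjoint unions to products.

\begin{prop}\label{prop:appendix}
Let $k$ be a field of characteristic zero. Left Kan extension along $\iota:\SmProj_k\to\Prop_k$ induces a symmetric monoidal equivalence $\Exc(\SmProj_k)\simeq\Exc(\Prop_k)$.
\end{prop}

\begin{proof}
For a connected $T\in\SmProj_k$, the smooth projective birational models $T'\to T$ form a cofiltered poset. For a presheaf of spectra $F$ on $\SmProj_k$, define its \emph{stalk} at $T$ by
\[
F_T\equiv\colim_{T'\to T}F(T').
\]
Stalks commute with colimits. By resolution of singularities, the stalk of $\iota^*\Sigma^\infty_+Y$ is $\Sigma^\infty_+Y(k(T))$ for every $Y\in\Prop_k$. On points with values in a field, a square \eqref{eq:square} is a pushout of sets along injections. So the stalks annihilate $\iota^*\Sigma^\infty_+\varnothing$ and the total cofiber of $\iota^*\Sigma^\infty_+$ of every abstract blow-up square. In particular, they factor through the localization $\Exc(\SmProj_k)$.

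The stalks are jointly conservative on $\Exc(\SmProj_k)$. Indeed, suppose that $F$ is excisive and that all of its stalks vanish. Let $T$ be connected, and assume inductively that $F$ vanishes in dimensions less than $\dim T$. Then $F(T)\simeq F(T')$ whenever $T'\to T$ is a composite of blow-ups along smooth nowhere dense centers. By Hironaka's principalization theorem, every model is dominated by such a $T'$. Hence $F(T)\simeq F_T\simeq0$.

It follows that the colimit-preserving functor $\iota^*$ descends to the localizations. So does its fully faithful symmetric monoidal left adjoint $\iota_!$. Thus $\iota_!:\Exc(\SmProj_k)\to\Exc(\Prop_k)$ is fully faithful.

Finally, by Chow's lemma and resolution of singularities, every nonempty $Y\in\Prop_k$ fits into a square \eqref{eq:square} in which $Y'$ is smooth and projective and $C$ and $E$ have smaller dimension, once $Y$ has been replaced by its reduction. That replacement is harmless, since $Y_{\mathrm{red}}\to Y$ forms an abstract blow-up square with $Y'=\varnothing$. By induction on dimension, smooth projective varieties generate $\Exc(\Prop_k)$, and so $\iota_!$ is essentially surjective.
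\end{proof}

\end{document}
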